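\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage{a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{result}{A\hspace{-0.1cm}}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title{Cycle factors in pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
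\maketitle

\begin{abstract}
An $(n,d,\lambda)$-graph is a $d$-regular graph on $n$ vertices whose non-trivial eigenvalues have absolute value at most $\lambda$. Such a graph contains a cycle of length $2k+1$ once $\lambda^{2k-1}\le \eps d^{2k}/n$, and constructions of Alon and of Alon and Kahale show that this is best possible up to the constant $\eps$. We prove that the same condition forces a partition of the whole vertex set into cycles of length $2k+1$. For triangles this was conjectured by Krivelevich, Sudakov and Szab\'o and proved by Morris. Our result gives the optimal eigenvalue condition for all the remaining odd cycles.

More generally, we show that these graphs contain every $2$-factor of girth at least $2k+1$, and every spanning subdivision of a bounded degree graph in which all the paths have length at least $2k+1$.
\end{abstract}

\section{Introduction}
An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices, with $d\ge1$, in which all the adjacency eigenvalues other than the largest have absolute value at most $\lambda$. When $\lambda$ is much smaller than $d$, the edges of such a graph are distributed like those of a random graph of density $d/n$. A central question about these graphs is how small $\lambda$ must be in order to force a given subgraph (see the survey \cite{KS}). The answer is known up to a constant factor for only a few subgraphs.

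One of them is the triangle. A short calculation shows that $\lambda\le\eps d^2/n$ forces a triangle, and Alon \cite{Alon} constructed triangle-free graphs with $\lambda=O(d^2/n)$. An \emph{$F$-factor} is a collection of vertex-disjoint copies of $F$ covering all the vertices. In 2004 it was conjectured that a triangle factor costs only a constant factor more than a single triangle.

\begin{conjecture}[Krivelevich, Sudakov and Szab\'o \cite{KSS}]\label{Conj_KSS}
There is an $\eps>0$ such that every $(n,d,\lambda)$-graph with $3\mid n$ and $\lambda\le\eps d^2/n$ has a triangle factor.
\end{conjecture}

\noindent
Krivelevich, Sudakov and Szab\'o proved this for $\lambda=o(d^3/(n^2\log n))$. Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP} weakened the assumption to $\lambda\le\eps d^{5/2}/n^{3/2}$, and Nenadov \cite{Nenadov} came within a factor of $\log n$ of the conjecture. Han, Kohayakawa and Person \cite{HKP} found an almost spanning collection of triangles under the conjectured assumption. Conjecture~\ref{Conj_KSS} was finally proved by Morris \cite{Morris}.

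The condition for a single copy is also known for longer odd cycles. If $\lambda^{2k-1}\le\eps d^{2k}/n$, then there is a cycle of length $2k+1$ (see \cite{KS}), and Tur\'an-type strengthenings of this were obtained in \cite{AHS,BLS}. On the other hand, Alon and Kahale \cite{AK} extended Alon's construction to give $C_{2k+1}$-free graphs with $d=\Theta(n^{2/(2k+1)})$ and $\lambda=O(\sqrt d)$ (see also \cite{KS}). These graphs have $\lambda^{2k-1}=O(d^{2k}/n)$. Thus Conjecture~\ref{Conj_KSS} has an analogue for every odd cycle.

\begin{problem}\label{Problem_Main}
Let $k\ge2$. Does the condition $\lambda^{2k-1}\le\eps d^{2k}/n$ force a $C_{2k+1}$-factor when $2k+1$ divides $n$?
\end{problem}

\noindent
Combining his theorem with work of Han, Kohayakawa, Morris and Person \cite{HKMP}, Morris showed that $\lambda\le\eps d^2/n$ forces every $2$-factor. We are not aware of a weaker sufficient condition for factors of any fixed odd cycle. That condition can only hold when $d=\Omega(n^{2/3})$, whereas Problem~\ref{Problem_Main} allows degrees of order $n^{2/(2k+1)}$. In this paper we answer the problem positively.

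\begin{theorem}\label{Theorem_Factor}
For every $k\ge1$ there is an $\eps>0$ such that every $(n,d,\lambda)$-graph with $(2k+1)\mid n$ and $\lambda^{2k-1}\le\eps d^{2k}/n$ has a $C_{2k+1}$-factor.
\end{theorem}

\noindent
By the constructions above, this is optimal for every $k$, apart from the value of $\eps$. For example, among graphs with $\lambda=O(\sqrt d)$, degree $Cn^{2/5}$ guarantees a $C_5$-factor, while degree $cn^{2/5}$ does not guarantee a single $C_5$.

\subsection*{2-factors and subdivisions}
Our proof does not need the cycles to have the same length. Call a graph an \emph{$(\ell,\Delta)$-subdivision} if it is obtained from a multigraph with all degrees between $1$ and $\Delta$ by replacing the edges with internally disjoint paths of length at least $\ell$. Loops are allowed, and they are replaced by cycles.

\begin{theorem}\label{Theorem_Subdivision}
For all $k\ge1$ and $\Delta\ge2$ there is an $\eps>0$ such that every $(n,d,\lambda)$-graph with $\lambda^{2k-1}\le\eps d^{2k}/n$ contains every $(2k+1,\Delta)$-subdivision on $n$ vertices.
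\end{theorem}

\noindent
Taking the multigraph to be a disjoint union of loops gives the following, which contains Theorem~\ref{Theorem_Factor}.

\begin{corollary}\label{Corollary_2Factor}
For every $k\ge1$ there is an $\eps>0$ such that every $(n,d,\lambda)$-graph with $\lambda^{2k-1}\le\eps d^{2k}/n$ contains every $2$-regular graph on $n$ vertices with girth at least $2k+1$.
\end{corollary}

\noindent
The case $k=1$ of this corollary is the theorem of Morris. For very long cycles, weaker assumptions are known to suffice. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved that $\lambda\le\eps d$ forces a Hamilton cycle, and Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} found factors into cycles of polylogarithmic length when $d/\lambda$ is polylogarithmic.

\section{Proof overview}
All our results follow from a partite statement, Theorem~\ref{Theorem_Ring}. There the vertices are split into $r$ cyclically ordered parts, where $r\in\{2k+1,2k+2\}$, and we look for a factor of $r$-cycles with one vertex in each part. We use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, in the distributive form due to Montgomery \cite{Montgomery}.

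\subsection{Exchanging arcs}
The proofs of Nenadov and Morris are based on pairs of triangles with a common edge. Such a pair allows one vertex to be exchanged for another. The corresponding structure for a longer cycle contains a $4$-cycle, and in graphs as sparse as ours we cannot count on any $4$-cycles. Instead we exchange about half of a cycle at a time. Cut each cycle into two paths of nearly equal length, called \emph{arcs}, and view the cycle as an edge joining these arcs.

\begin{result}\label{Result_Expander}
After a small proportion of the cycles is deleted, the resulting graph on the arcs is an expander.
\end{result}

See Lemmas~\ref{Lemma_Mixing} and~\ref{Lemma_Core} for precise statements. The error term in the proof of A\ref{Result_Expander} is small under the same condition that gives a single cycle, and this is why we obtain the optimal bound. By following a random walk of length $O(\log n)$ in the expander, we can exchange an arc for any other arc in the same position.

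\subsection{Absorption}
An arc with $k+1$ vertices consists of one vertex followed by an arc with $k$ vertices. Suppose that we exchange $uQ$ for $vQ'$, and at the same time exchange $Q'$ for $Q$. The net effect is to exchange $u$ for $v$. This recovers the exchange of single vertices, and leads to the following.

\begin{result}\label{Result_Absorb}
For a random set $R$ of $n^{1-c}$ vertices there is a small set $A$ such that $A\cup S$ can be partitioned into cycles for every $S\subseteq R$ which meets all the parts equally.
\end{result}

The precise statement is Lemma~\ref{Lemma_Absorbing_Set}.

\subsection{Covering the other vertices}
It remains to cover everything outside $A\cup R$, using some vertices of $R$ if necessary. A few vertices may behave badly, and we cover these first with Haxell's matching theorem.

\begin{result}\label{Result_Fractional}
After the exceptional vertices are covered, the remaining vertices have a fractional cycle factor in which all the weights are small.
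\end{result}

See Lemmas~\ref{Lemma_Cover} and~\ref{Lemma_Fractional}. The R\"odl nibble turns this fractional factor into an almost spanning collection of cycles. Fractional triangle factors were found in \cite{KSS}, and were combined with the nibble in \cite{HKP}. The vertices left over by the nibble are spread out like a random set, so we can cover them using $R$. This way of completing a random-like matching from a random reserve is well established, see for example \cite{MPS,DP}.

\section{Preliminaries}
\subsection{Basic notation}
We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm. The all-ones vector and matrix are $\mathbf 1$ and $J$.

Fix $r\ge3$. We consider graphs $G$ whose vertex set $V$ is split into parts $V_1,\dots,V_r$ of size $n$, with indices taken modulo $r$. Let $M_h$ be the adjacency matrix between $V_h$ (rows) and $V_{h+1}$ (columns). In such a graph, a \emph{cycle} always means a cycle $x_1\dots x_r$ with $x_h\in V_h$. For $0\le j\le r-1$, an \emph{arc of type $(h,j)$} is a path $x_0\dots x_j$ with $x_t\in V_{h+t}$, and $j$ is its \emph{length}. We identify arcs and cycles with their vertex sets. A set of vertices is \emph{balanced} if it has equally many vertices in all the parts, and \emph{tileable} if it can be partitioned into cycles.

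\subsection{Asymptotic notation}
To avoid a long hierarchy of constants, we work with sequences of graphs. A term $o(1)$ tends to zero along the sequence, uniformly over all the vertices, sets and functions under consideration. Every statement is made for all sufficiently late members of the sequence.

\begin{definition}
Let $r\ge3$ and $k=\lfloor(r-1)/2\rfloor$. A \emph{ring} is a sequence of $r$-partite graphs as above, with parameters $n,d,\lambda$ satisfying $1\le d\le n$, for which the following hold.
\begin{enumerate}[(i)]
\item Every row sum and column sum of every $M_h$ is $(1+o(1))d$.
\item The matrices $E_h=M_h-\frac dnJ$ satisfy $\|E_h\|\le\lambda$.
\item $\lambda\ge\sqrt d$ and $\lambda^{2k-1}=o(d^{2k}/n)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{Theorem_Ring}
The vertex set of a ring is tileable.
\end{theorem}

From now until the end of Section~\ref{Section_Ring_Proof}, $G$ is a ring, and constants implicit in $O(\cdot)$ depend only on $r$. Put
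\[
\theta=\lambda/d,\qquad N=n/d,\qquad \eps=N\theta^{2k-1},\qquad D=d^r/n.
\]
By (iii) we have $\eps\to0$. Since $N\ge1$, it follows that $\theta\to0$ and $d\ge\theta^{-2}\to\infty$. We also have
\begin{equation}\label{Eq_Parameters}
n\le d^{k+1/2},\qquad d^{3/2}\le D\le d^{r-1},\qquad d\lambda^{r-2}=N\theta^{r-2}D\le\eps D.
\end{equation}
In particular $\log n=O(\log d)$.

\subsection{Probabilistic tools}
\begin{lemma}[Chernoff bound, see \cite{Hoeffding}]\label{Lemma_Chernoff}
Let $Y$ be a sum of random variables in $[0,1]$ which are independent, or are sampled without replacement from a fixed list. If $\E Y\le\mu$ and $0<t\le\mu$, then $\P(|Y-\E Y|\ge t)\le2e^{-t^2/3\mu}$.
\end{lemma}

For a set $S$ of vertices in a graph, $\vol(S)$ is the sum of their degrees.

\begin{lemma}[Cheeger's inequality, see \cite{SJ}]\label{Lemma_Cheeger}
Let $\Gamma$ be a graph without isolated vertices. Suppose that at least $\phi\vol(S)$ edges leave every set $S$ with $\vol(S)\le e(\Gamma)$. Then the second largest eigenvalue of the simple random walk on $\Gamma$ is at most $1-\phi^2/2$.
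\end{lemma}

\subsection{Matchings}
\begin{theorem}[Haxell \cite{Haxell}]\label{Theorem_Haxell}
Let $\cF_1,\dots,\cF_s$ be families of sets of size at most $L$. Suppose that for every non-empty $I\subseteq[s]$ and every set $U$ with $|U|\le2L|I|$, some member of $\bigcup_{i\in I}\cF_i$ is disjoint from $U$. Then there are pairwise disjoint sets $F_i\in\cF_i$.
\end{theorem}

\begin{corollary}\label{Corollary_Haxell}
Let $F_1,\dots,F_s$ be random sets of size at most $L$ with $\sum_i\P(z\in F_i)\le1/4L$ for every $z$. Then we can choose a possible value of each $F_i$ so that these values are pairwise disjoint.
\end{corollary}
\begin{proof}
For $I$ and $U$ as in Theorem~\ref{Theorem_Haxell}, we have $\sum_{i\in I}\P(F_i\cap U\ne\emptyset)\le|U|/4L<|I|$.
\end{proof}

We use the following form of the nibble. A weight function is a non-negative function on the edges, extended additively to sets of edges.

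\begin{theorem}[Ehard, Glock and Joos \cite{EGJ}]\label{Theorem_Nibble}
Let $r\ge2$, $\sigma\in(0,1)$ and $\sigma'=\sigma/50r^2$, and let $\Delta$ be sufficiently large. Let $H$ be an $r$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1-\sigma}$, and at most $\exp(\Delta^{\sigma'^2})$ edges. Suppose that we are given at most $\exp(\Delta^{\sigma'^2})$ weight functions $\omega$, each satisfying $\omega(E(H))\ge\Delta^{1+\sigma}\max_e\omega(e)$. Then $H$ has a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\sigma'})\omega(E(H))/\Delta$ for all of them.
\end{theorem}

\begin{lemma}[Montgomery \cite{Montgomery}]\label{Lemma_Template}
For all large $m$ there is a bipartite graph of maximum degree at most $40$, with classes $U_0$ and $U_1\cup U_2$, where $|U_0|=3m$ and $U_1,U_2$ are disjoint sets of size $2m$, with the following property. For every $U'\subseteq U_2$ of size $m$, there is a perfect matching between $U_0$ and $U_1\cup U'$.
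\end{lemma}

\section{Counting cycles}
This section contains all the eigenvalue calculations for rings.

\subsection{Degrees and codegrees}
For $1\le j\le r$, $x\in V_h$ and $y\in V_{h+j}$, let $w_j(x,y)$ and $f_j(x,y)$ be the $(x,y)$ entries of $M_h\cdots M_{h+j-1}$ and $E_h\cdots E_{h+j-1}$ respectively. Thus $w_j(x,y)$ counts the arcs from $x$ to $y$ when $j<r$, and $w_r(x,x)$ counts the cycles through $x$.

Expand the first product using $M_t=\frac dnJ+E_t$. A term involving both kinds of factors contains two consecutive factors of different kinds. Their product has entries $o(d^2/n)$, because the row and column sums of $E_t$ are $o(d)$. In every factor, the absolute values in a row or column add up to at most $3d$. Therefore the whole term has entries $o(d^j/n)$, and so
\begin{equation}\label{Eq_Walks}
w_j(x,y)=(1+o(1))\frac{d^j}n+f_j(x,y).
\end{equation}
Every row and column of $E_t$ has squared norm at most $3d$. Hence, for all $x$ and $y$,
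\begin{equation}\label{Eq_Rows}
\sum_{y'}f_j(x,y')^2\le3d\lambda^{2j-2}\qquad\text{and}\qquad\sum_{x'}f_j(x',y)^2\le3d\lambda^{2j-2}.
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{Eq_Parameters}, for every $x$ and $1\le j\le r-1$ we get
\begin{equation}\label{Eq_Error}
\sum_y|f_j(x,y)|\,|f_{r-j}(y,x)|\le3d\lambda^{r-2}\le3\eps D.
\end{equation}

For $S,U\subseteq V$, let $\co(S,U)$ be the number of triples $(x,y,C)$ in which $x\in S$ and $y\in U$ are distinct vertices of the cycle $C$.

\begin{lemma}\label{Lemma_Counting}
The following hold.
\begin{enumerate}[(a)]
\item Every vertex lies in $(1+o(1))D$ cycles.
\item $\co(S,U)\le\big(8|S||U|/n+o(1)\sqrt{|S||U|}\big)D$ for all $S,U\subseteq V$.
\item For all sets $S_h\subseteq V_h$, there are $\big(\prod_h(|S_h|/n)+o(1)\big)d^r$ cycles inside $S_1\cup\dots\cup S_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{Eq_Walks}, since $|f_r(x,x)|\le3\eps D$ by \eqref{Eq_Error}.

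For (b), by summing over pairs of parts we may assume that $S\subseteq V_h$ and $U\subseteq V_{h+j}$ with $1\le j\le r-1$. Write $w=w_j(x,y)$, $w'=w_{r-j}(y,x)$, $a=2d^j/n$ and $a'=2d^{r-j}/n$. The number of cycles through $x$ and $y$ is
\[
ww'\le aw'+a'w+(w-a)_+(w'-a')_+\le aw'+a'w+|f_j(x,y)|\,|f_{r-j}(y,x)|.
\]
By \eqref{Eq_Walks}, the sum of $w$ over $S\times U$ is at most $a|S||U|+\lambda^j\sqrt{|S||U|}$, and similarly for $w'$. So the first two terms contribute at most $(8|S||U|/n+4\theta\sqrt{|S||U|})D$. By \eqref{Eq_Error}, applied either to the vertices of $S$ or to those of $U$, the last term contributes at most $3\eps D\min(|S|,|U|)$.

For (c), the number of cycles is $\tr(\Pi_1M_1\cdots\Pi_rM_r)$, where $\Pi_h$ is the coordinate projection onto $S_h$. Expand as before. The term without any $E_h$ is the main term. The term without any $J$ is at most $\|E_1\|_F\|E_2\|_F\lambda^{r-2}\le3\eps d^r$ in absolute value. Every other term is the trace of a matrix of rank at most one and norm at most $\theta d^r$.
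\end{proof}

\begin{lemma}\label{Lemma_Reservoir}
For fixed $\gamma\in(0,1)$, there is a set $X$ with $\lfloor\gamma n\rfloor$ vertices in each part such that $G-X$ is a ring and the following holds. Every $v\in V$ lies in $(\gamma^{r-1}+o(1))D$ cycles whose other vertices are all in $X$, and in $((1-\gamma)^{r-1}+o(1))D$ cycles whose other vertices are all outside $X$.
\end{lemma}
\begin{proof}
Choose $X$ at random. By Lemma~\ref{Lemma_Chernoff}, we may assume that every vertex has $(\gamma+o(1))d$ neighbours in $X$ in each adjacent part. Passing to a submatrix does not increase the norm. So $G[X]$ and $G-X$ are rings, with the same $\lambda$ and the same ratio $d/n$. This remains true if one vertex of either ring is replaced by an outside vertex $v$ of the same part. Now apply Lemma~\ref{Lemma_Counting}(a) to these rings.
\end{proof}

\subsection{Typical cycles}
A pair of vertices can be joined by far more arcs than average. We discard the cycles through such pairs. Put
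\[
K=\min\{(\theta+\eps)^{-1/2},\log n\}\qquad\text{and}\qquad m_j=\frac{d^j}n+\Big(\frac{\lambda^2}d\Big)^{j-1}=\frac{d^j}n\big(1+N\theta^{2j-2}\big)\quad\text{for }j\ge0,
\]
and note that $K\to\infty$. An arc of length $j\ge1$ from $x$ to $y$ is \emph{typical} if $w_j(x,y)\le Km_j$. All arcs of length $0$ are typical. A cycle is \emph{typical} if all the arcs on it are typical.

\begin{lemma}\label{Lemma_Typical}
All but $o(d^r)$ cycles are typical.
\end{lemma}
\begin{proof}
Fix $h$ and $1\le j\le r-1$, and let $F$ be the set of pairs in $V_h\times V_{h+j}$ with $w_j>Km_j$. On $F$ we have $w_j\le2|f_j|$ by \eqref{Eq_Walks}. So \eqref{Eq_Rows} gives $\sum_Fw_j\le4\sum f_j^2/(Km_j)\le12nd^j/K$. Using \eqref{Eq_Walks} and \eqref{Eq_Error}, the number of cycles whose arc of type $(h,j)$ is not typical is
\[
\sum_{(x,y)\in F}w_j(x,y)w_{r-j}(y,x)\le\frac{2d^{r-j}}n\sum_Fw_j+2\sum_{x,y}|f_j(x,y)|\,|f_{r-j}(y,x)|\le\Big(\frac{24}K+6\eps\Big)d^r.\qedhere
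\]
\end{proof}

Let $D_i=d^{r-i}/n$, which is roughly the average number of cycles through an arc of length $i$, and let $\tau=d^{-2/5}$. The next lemma shows that the typical cycles through a short arc are not concentrated on any other vertex.

\begin{lemma}\label{Lemma_Spread}
Let $P$ be an arc of length $i\le r-1-k$ and let $z\notin P$. Then at most $\tau D_i$ typical cycles contain both $P$ and $z$. In particular, any two vertices lie in at most $\tau D$ typical cycles.
\end{lemma}
\begin{proof}
Such a cycle consists of $P$, a typical arc from the end of $P$ to $z$, and a typical arc from $z$ to the start of $P$. The lengths $j,j'\ge1$ of these two arcs are determined by the part containing $z$, and $j+j'=r-i\ge k+1$. So the number of cycles is at most
\[
K^2m_jm_{j'}\le\frac{K^2D_i}n\big(3N+N^2\theta^{2k-2}\big)=K^2D_i\Big(\frac3d+\frac\eps\lambda\Big)\le\frac{4K^2D_i}{\sqrt d}\le\tau D_i.\qedhere
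\]
\end{proof}

\subsection{A mixing lemma for arcs}
Call $i$ a \emph{middle length} if $k-1\le i\le r-1-k$. Both $k-1$ and $k$ are middle lengths. Deleting the vertices of an arc of type $(h,i)$ from a cycle leaves the \emph{complementary arc}, which has type $(h+i+1,r-2-i)$. If $i$ is a middle length, then so is $r-2-i$. The \emph{density} of a set $\cP$ of arcs of type $(h,i)$ is $|\cP|/(nd^i)$. The set of all arcs of a given type has density $1+o(1)$.

\begin{lemma}\label{Lemma_Mixing}
Let $i$ be a middle length. Let $\cP$ be a set of typical arcs of type $(h,i)$ with density $\alpha$, and let $\cQ$ be a set of typical arcs of the complementary type with density $\beta$. Then at most $\big(\alpha\beta+o(1)\sqrt{\alpha\beta}\big)d^r$ cycles consist of an arc of $\cP$ and an arc of $\cQ$.
\end{lemma}
\begin{proof}
Let $i'=r-2-i$. By symmetry we may assume that $i\le i'$, so that $i\ge k-1$ and $i'\ge k$. Let $\Phi$ be the matrix whose $(x,y)$ entry is the number of arcs in $\cP$ from $x$ to $y$, and define $\Psi$ in the same way from $\cQ$. The number of cycles is $\tr(\Phi M_{h+i}\Psi M_{h-1})$. Write $E=E_{h+i}$ and $E'=E_{h-1}$, and expand this trace into four terms.

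The term with two factors $J$ equals $(d/n)^2|\cP||\cQ|=\alpha\beta d^r$.

The row and column sums of $\Phi$ are at most $(2d)^i$. So $\Phi\mathbf 1$ and $\Phi^T\mathbf 1$ have squared norm at most $(2d)^i|\cP|=O(\alpha nd^{2i})$, and similarly for $\Psi$. Each term with one factor $J$ is therefore
\[
O\Big(\frac dn\cdot\lambda\cdot\sqrt{\alpha n}\,d^i\cdot\sqrt{\beta n}\,d^{i'}\Big)=O\big(\theta\sqrt{\alpha\beta}\,d^r\big).
\]

The last term satisfies $|\tr(\Phi E\Psi E')|\le\|\Phi E\|_F\|\Psi E'\|_F$. If $i\ge1$, then the entries of $\Phi$ are at most $Km_i$, so $\|\Phi E\|_F^2\le\lambda^2Km_i|\cP|$. If $i=0$, then $\Phi E$ consists of $|\cP|$ rows of $E$ and some zero rows, so $\|\Phi E\|_F^2\le3d|\cP|\le3\lambda^2m_0|\cP|$. In both cases
\[
\|\Phi E\|_F^2\le3K\alpha d^{2i+2}(\theta^2+N\theta^{2i})\le3K\alpha d^{2i+2}(\theta^2+\eps/\theta).
\]
In the same way, $i'\ge k$ gives $\|\Psi E'\|_F^2\le3K\beta d^{2i'+2}(\theta^2+\eps\theta)$. Since $(\theta^2+\eps/\theta)(\theta^2+\eps\theta)\le(\theta+\eps)^2$, the last term is at most $3K(\theta+\eps)\sqrt{\alpha\beta}\,d^r$. By the choice of $K$ we have $K(\theta+\eps)\to0$.
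\end{proof}

\begin{corollary}\label{Corollary_Volume}
Let $i$ be zero or a middle length, and let $\cP$ be any set of arcs of type $(h,i)$ with density $\alpha$. Then $(\alpha+o(1))d^r$ typical cycles contain an arc of $\cP$.
\end{corollary}
\begin{proof}
For the upper bound, use Lemma~\ref{Lemma_Counting}(a) if $i=0$. Otherwise apply Lemma~\ref{Lemma_Mixing} to the typical arcs of $\cP$ and to all the typical arcs of the complementary type. There are $(1+o(1))d^r$ typical cycles in total, so the lower bound follows from the upper bound for the arcs outside $\cP$.
\end{proof}

\section{Absorption}
The goal of this section is to prove Lemma~\ref{Lemma_Absorbing_Set}. Throughout it we fix $\delta=1/4r^2$.

\subsection{An expander on the arcs}
For a family $\cC$ of cycles and a middle length $i$, define a bipartite graph $\Gamma_{h,i}$ as follows. Each cycle of $\cC$ gives one edge, which joins its arc of type $(h,i)$ to the complementary arc. The nodes of $\Gamma_{h,i}$ are the arcs which occur in this way.

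\begin{lemma}\label{Lemma_Core}
There is a family $\cC$ of $(1+o(1))d^r$ typical cycles and an integer $t_0=O(\log n)$ with the following properties.
\begin{enumerate}[(a)]
\item If $i$ is zero or a middle length, then every arc of length $i$ lies in no cycles of $\cC$ or in at least $\delta D_i$ of them.
\item In each graph $\Gamma_{h,i}$, the simple random walk from a node $P$ is at a node $P'$ at time $t\ge t_0$ with probability $(1\pm\frac12)\deg(P')/|\cC|$, provided that $t$ has the appropriate parity.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with all the typical cycles. As long as some arc violates (a), select it and delete all the remaining cycles through it. Let $\cC$ be the final family and let $b$ be the number of deleted cycles.

Call an arc of length $i$ \emph{poor} if it lies in fewer than $D_i/2$ typical cycles. By Corollary~\ref{Corollary_Volume}, the poor arcs of each relevant type have density $o(1)$. So the steps which select poor arcs delete $o(d^r)$ cycles. Every other selected arc of length $i$ lies in at least $D_i/2$ cycles which are eventually deleted, while its own step deletes at most $\delta D_i$ cycles. A cycle has $r^2$ arcs, so these steps delete at most $2\delta r^2b=b/2$ cycles in total. Hence $b=o(d^r)$.

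For (b), consider a set $\cP\cup\cQ$ of nodes with volume $\nu d^r\le|\cC|$, where $\cP$ and $\cQ$ lie on different sides. Let $s$ be the sum of their densities. We have $\nu\ge\delta s$ by (a), and $\nu=s+o(1)$ by Corollary~\ref{Corollary_Volume}. By Lemma~\ref{Lemma_Mixing},
\[
2e(\cP,\cQ)\le(s/2+o(1))sd^r.
\]
If $s\le\delta$, then this is at most $(1/2+o(1))\nu d^r$ because $\nu\ge\delta s$. If $s>\delta$, then the same bound holds because $\nu=(1+o(1))s$ and $s\le1+o(1)$. So at least $\nu d^r/3$ edges leave $\cP\cup\cQ$.

The spectrum of the walk on a bipartite graph is symmetric. So, by Lemma~\ref{Lemma_Cheeger}, the eigenvalues $1$ and $-1$ are simple and all the others have absolute value at most $17/18$. By the spectral decomposition, the probability in (b) differs from $\deg(P')/|\cC|$ by at most $(17/18)^t\sqrt{\deg(P')/\deg(P)}$. Thus we can take $t_0=\lceil18\log(2|\cC|)\rceil$.
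\end{proof}

Fix such a family $\cC$, and let $Z$ be the set of vertices which lie in a cycle of $\cC$. Only $o(d^r)$ cycles are outside $\cC$, so Lemma~\ref{Lemma_Counting}(a) gives $|V\setminus Z|=o(n)$. By Lemmas~\ref{Lemma_Spread} and~\ref{Lemma_Core}(a), we have the following for every arc $P$ of zero or middle length which lies in a cycle of $\cC$.
\begin{equation}\label{Eq_Step}
\text{A uniformly random cycle of $\cC$ through $P$ contains a given $z\notin P$ with probability at most $\tau/\delta$.}
\end{equation}

\subsection{Random links}
A \emph{link} of length $t$ from $P$ to $P'$ is a simple random walk $P=P_0,P_1,\dots,P_t$ in $\Gamma_{h,i}$, conditioned on $P_t=P'$. Its \emph{inner nodes} are $P_1,\dots,P_{t-1}$. Since the walk is reversible, the reversal of this link is a link from $P'$ to $P$.

\begin{lemma}\label{Lemma_Link}
A link of length $t$ has the following properties.
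\begin{enumerate}[(a)]
\item If $s\le t-t_0$, then any event determined by $P_0,\dots,P_s$ is at most three times as likely as it is for the unconditioned walk.
\item If $t\ge2t_0$, then a given inner node contains a given vertex with probability $O(\tau)$.
\item If $t=4t_0$, then two given inner nodes share a vertex with probability $O(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conditioning multiplies the probability of $P_0,\dots,P_s$ by a ratio. Its numerator is the probability of walking from $P_s$ to $P'$ in $t-s$ steps, and its denominator is the probability of walking from $P$ to $P'$ in $t$ steps. So (a) follows from Lemma~\ref{Lemma_Core}(b).

For (b), by reversing the link if necessary, we may assume that the node is $P_s$ with $1\le s\le t-t_0$. Now use (a), and apply \eqref{Eq_Step} to $P_{s-1}$.

For (c), let the nodes be $P_s$ and $P_{s'}$ with $s<s'$. If $s'\ge2t_0$, then condition on $P_{s'}$ and apply (b) to the link $P_0,\dots,P_{s'}$. Otherwise condition on $P_s$ and apply (b) to the link $P_s,\dots,P_t$.
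\end{proof}

Suppose that $t$ is even and that the nodes of a link are pairwise disjoint, and let $I$ be the union of the inner nodes. Any two consecutive nodes form a cycle. Pairing up the nodes from either end shows that
\begin{equation}\label{Eq_Link}
\text{both $I\cup P$ and $I\cup P'$ are tileable.}
\end{equation}

\subsection{Absorbers}
Let $T$ consist of one vertex from each part. An \emph{absorber} for $T$ is a set $A_T$, disjoint from $T$, such that both $A_T$ and $A_T\cup T$ are tileable.

\begin{lemma}\label{Lemma_Absorber}
There are numbers $0\le\pi(u,z)\le d^{-1/3}$, for $u\in Z$ and $z\in V$, such that all the sums $\sum_z\pi(u,z)$ and $\sum_u\pi(u,z)$ are $O(\log n)$ and the following holds. Every $T\subseteq Z$ with one vertex in each part has a random absorber $A_T$ of size $O(\log n)$ such that, for every $z\in V$,
\begin{equation}\label{Eq_Load}
\P(z\in A_T)=O\Big(\sum_{u\in T}\pi(u,z)+\frac{\log n}n\Big).
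\end{equation}
\end{lemma}
\begin{proof}
For $u\in Z\cap V_h$, choose a uniformly random cycle of $\cC$ through $u$. Let $P(u)$ be its arc of type $(h,k)$, and let $Q(u)=P(u)-u$, which has type $(h+1,k-1)$. Run simple random walks for $2t_0$ steps from $P(u)$ in $\Gamma_{h,k}$ and from $Q(u)$ in $\Gamma_{h+1,k-1}$. List $Q(u)$ together with the $4t_0$ nodes reached by these steps. Let $\pi(u,z)$ be the expected number of entries of this list which contain $z$.

Clearly $\sum_z\pi(u,z)=O(\log n)$, and \eqref{Eq_Step} gives $\pi(u,z)=O(\tau\log n)\le d^{-1/3}$. To bound the sum over $u\in Z\cap V_h$, note that each cycle of $\cC$ is chosen by its vertex in $V_h$ with probability at most $1/\delta D$. So the sum is at most $|\cC|/\delta D$ times the corresponding expectation when the initial cycle is uniform in $\cC$. In that case each step of either walk uses a uniformly random edge, so each entry of the list contains $z$ with probability at most $2D/|\cC|$. Hence $\sum_u\pi(u,z)=O(\log n)$.

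Now let $T=\{u_1,\dots,u_r\}$ with $u_h\in V_h$. Choose a uniformly random cycle $C=v_1\dots v_r$ of $\cC$. Then, independently for each $h$, choose $P(u_h),Q(u_h)$ and $P(v_h),Q(v_h)$ as above. Finally choose independent links of length $4t_0$ from $P(u_h)$ to $P(v_h)$ and from $Q(u_h)$ to $Q(v_h)$. Let $I_h$ and $I_h'$ be the unions of their inner nodes, and put
\[
S_h=Q(u_h)\cup Q(v_h)\cup I_h\cup I_h'\qquad\text{and}\qquad A_T=C\cup S_1\cup\dots\cup S_r.
\]

Consider the sets $T$ and $C$, the arcs $Q(u_h)$ and $Q(v_h)$, and all the inner nodes. There are $O(\log n)$ of these sets. The cycle $C$ meets $T$ with probability $O(1/n)$. Any other two of the sets meet with probability $O(\tau)$, by \eqref{Eq_Step} and Lemma~\ref{Lemma_Link}(b) and (c). So they are pairwise disjoint with probability $1-o(1)$. When this happens, \eqref{Eq_Link} shows that both
\[
S_h+u_h=\big(I_h\cup P(u_h)\big)\cup\big(I_h'\cup Q(v_h)\big)\quad\text{and}\quad S_h+v_h=\big(I_h\cup P(v_h)\big)\cup\big(I_h'\cup Q(u_h)\big)
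\]
are tileable. The sets $S_h+v_h$ partition $A_T$, while $C$ and the sets $S_h+u_h$ partition $A_T\cup T$. So $A_T$ is an absorber.

Applying Lemma~\ref{Lemma_Link}(a) to each link and to its reversal gives
\[
\P(z\in S_h)\le3\pi(u_h,z)+3\E\,\pi(v_h,z).
\]
Every vertex lies in $C$ with probability $O(1/n)$, so $\E\,\pi(v_h,z)=O(\log n/n)$. This proves \eqref{Eq_Load}. Conditioning on the disjointness event increases probabilities by a factor of at most $1+o(1)$.
\end{proof}

\subsection{The absorbing set}
\begin{lemma}\label{Lemma_Absorbing_Set}
Every ring has a set $Z$ with $|V\setminus Z|=o(n)$ for which the following holds. Let $m$ be an integer with $d^{-1/4}\le m/n\le\log^{-3}n$, and let $R$ be the union of independent uniformly random $m$-subsets of the sets $Z\cap V_h$. With probability $1-o(1)$, there is a set $A$ of size $o(n)$, disjoint from $R$, such that $A\cup S$ is tileable for every balanced $S\subseteq R$.
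\end{lemma}
\begin{proof}
Let $Z$ be as above and put $\rho=m/n$. In each $Z\cap V_h$, choose at random disjoint sets $R_h$, $R_h'$ and $R_h''$ of sizes $m$, $m$ and $2m$. Let $R=\bigcup_hR_h$, and let $R^+$ be the union of all these sets. Apply Lemma~\ref{Lemma_Chernoff} in each part to the numbers $d^{1/3}\pi(u,z)$. Since $\rho d^{1/3}\ge d^{1/12}$, with probability $1-o(1)$ we have
\begin{equation}\label{Eq_Sampled}
\sum_{z'\in R^+}\pi(u,z')=O(\rho\log n)\quad\text{and}\quad\sum_{u'\in R^+}\pi(u',z)=O(\rho\log n)\qquad\text{for all $u\in Z$ and $z\in V$.}
\end{equation}
We show that $A$ exists whenever \eqref{Eq_Sampled} holds.

First we define an $r$-uniform hypergraph $\cT$ on $R^+$. Take $r$ copies of the graph in Lemma~\ref{Lemma_Template}, sharing the abstract class $U_0$, where the $h$th copy has $U_1=R_h''$ and $U_2=R_h\cup R_h'$. For each $x\in U_0$, add to $\cT$ all the sets which consist of one neighbour of $x$ from each copy. Also partition $\bigcup_hR_h'$ into $m$ \emph{spare} edges, each with one vertex in every part, and add these to $\cT$. Then $\cT$ has maximum degree $O(1)$.

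Let $S\subseteq R$ have $s$ vertices in each part. We claim that $\cT$ has a matching covering exactly $(R^+\setminus R)\cup S$. Take any $s$ spare edges. This leaves exactly $m$ vertices of each $R_h\cup R_h'$ to be covered. By Lemma~\ref{Lemma_Template}, these vertices together with $R_h''$ can be matched to $U_0$. The $r$ partners of each $x\in U_0$ form an edge of $\cT$, which proves the claim.

For each edge $T$ of $\cT$, take the random absorber from Lemma~\ref{Lemma_Absorber}. By \eqref{Eq_Load} and \eqref{Eq_Sampled}, it meets $R^+$ with probability $O(\rho\log n)=o(1)$. Condition on it avoiding $R^+$. Then every vertex $z$ satisfies
\[
\sum_{T\in\cT}\P(z\in A_T)=O(\rho\log n)=O(\log^{-2}n).
\]
The absorbers have size $O(\log n)$, so by Corollary~\ref{Corollary_Haxell} we can choose them to be pairwise disjoint. Let $A=(R^+\setminus R)\cup\bigcup_TA_T$, so that $|A|=O(m\log n)=o(n)$. Given $S$, take the matching found above. Tile $A_T\cup T$ for the edges $T$ in this matching, and tile $A_T$ for all the other edges.
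\end{proof}

\section{Regularization}
The nibble needs a hypergraph which is regular up to a polynomially small error. Our degrees are much less accurate than this, and some vertices may lie in no typical cycles at all. The two lemmas of this section deal with these problems.

\subsection{Covering exceptional vertices}
\begin{lemma}\label{Lemma_Cover}
Let $X$ be as in Lemma~\ref{Lemma_Reservoir}, and let $B\subseteq V$ have size $o(n)$. Then there is a tileable set $B^+$ with $B\subseteq B^+\subseteq B\cup X$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lemma_Counting}(b), we have $\co(S,U)=o(D|S|)$ whenever $\emptyset\ne S\subseteq B$ and $|U|\le2r|S|$. In particular, every non-empty $S\subseteq B$ has a vertex $v$ with $\co(\{v\},S)=o(D)$. Choosing the vertices from last to first, we can order $B$ as $v_1,\dots,v_s$ so that $\co(\{v_i\},\{v_1,\dots,v_i\})=o(D)$ for all $i$.

Let $\cF_i$ consist of the sets $C-v_i$, where $C$ is a cycle through $v_i$ and $C-v_i\subseteq X\setminus\{v_1,\dots,v_i\}$. Then $|\cF_i|\ge\gamma^{r-1}D/2$. For $S$ and $U$ as above, the families $\cF_i$ with $v_i\in S$ have only $o(D|S|)$ members in total which meet $U$. So Theorem~\ref{Theorem_Haxell} gives pairwise disjoint sets $F_i\in\cF_i$.

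For $i=1,\dots,s$ in turn, keep the cycle $F_i+v_i$ unless $v_i$ lies in a cycle which was kept earlier. The kept cycles cover $B$. If the $i$th and $j$th cycles are kept, where $i<j$, then $v_i\notin F_j$ by the definition of $\cF_j$, and $v_j\notin F_i$ by the rule for keeping cycles. So the kept cycles are disjoint.
\end{proof}

\subsection{Fractional factors}
\begin{lemma}\label{Lemma_Fractional}
There is an $\eta=\eta(r)>0$ with the following property. Let $W$ be a balanced set with at least $n/2$ vertices in each part. Let $\cH$ be a family of cycles inside $W$ such that every vertex of $W$ lies in at least $(1-\eta)D$ of them. Then there are weights $x_C\in[0,2/D]$, for $C\in\cH$, with $\sum_{C\ni v}x_C=1$ for every $v\in W$.
\end{lemma}
\begin{proof}
For $y:W\to\mathbb R$, write $y(C)=\sum_{v\in C}y(v)$. By the separating hyperplane theorem, it is enough to show that every such $y$ satisfies
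\begin{equation}\label{Eq_Dual}
D\sum_{v\in W}y(v)\le2\sum_{C\in\cH}y(C)_+=\sum_{C\in\cH}y(C)+\sum_{C\in\cH}|y(C)|.
\end{equation}
Neither side changes if we add a constant to $y$ on each $W\cap V_h$, as long as these $r$ constants sum to zero. So we may assume that one number $a$ is a median of $y$ on every $W\cap V_h$. Extend $y$ by zero to $V$, and let $\Sigma$ be the sum of $|y(C)|$ over all the cycles of $G$.

\begin{claim}
$\Sigma\ge cD\|y\|_1$ for some $c=c(r)\in(0,1)$.
\end{claim}
\begin{proof}
By symmetry we may assume that $a\ge0$. Let $b$ be the $\lceil n/32\rceil$th largest value of $|y(v)|$. We first show that
\begin{equation}\label{Eq_Bulk}
bnD=O(\Sigma).
\end{equation}
By Lemma~\ref{Lemma_Counting}(c), it is enough to find subsets of the parts, each of size at least $n/64r$, such that all the cycles inside their union have $|y(C)|\ge b/2$. If $a\ge b/2r$, take the vertices with $y\ge a$ in every part. Suppose that $a<b/2r$. Some part has at least $n/64r$ vertices with $y\ge b$, or at least $n/64r$ vertices with $y\le-b$. Take these vertices. In the other parts, take the vertices with $y\ge a$ in the first case, and those with $y\le a$ in the second case. This proves \eqref{Eq_Bulk}.

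For $t>0$, let $S_t=\{v:|y(v)|>t\}$, so that $\|y\|_1=\int_0^\infty|S_t|\,dt$. Call $t$ \emph{good} if $t\ge2rb$ and $|S_{t/2r}|\le4r|S_t|$. The values of $t$ which fail the first condition contribute at most $2r^2bn$ to the integral. Those which fail the second contribute at most $\frac1{4r}\int_0^\infty|S_{t/2r}|\,dt=\|y\|_1/2$. Therefore
\begin{equation}\label{Eq_Levels}
\|y\|_1/2\le2r^2bn+\int_{t\text{ good}}|S_t|\,dt.
\end{equation}
If $t$ is good, then $|S_{t/2r}|\le n/32$, and Lemma~\ref{Lemma_Counting}(b) gives $\co(S_t,S_{t/2r})\le(1/4+o(1))D|S_t|$. So at least $D|S_t|/2$ cycles have one vertex in $S_t$ and no other vertex in $S_{t/2r}$. Each of them has $|y(C)|>t/2$. Integrating over $t$ shows that the integral in \eqref{Eq_Levels} is at most $4\Sigma/D$. Together with \eqref{Eq_Bulk}, this proves the claim.
\end{proof}

Let $\eta=c/3$. Every vertex of $W$ lies in $(1\pm\eta)D$ cycles of $\cH$, and in at most $2\eta D$ other cycles. Hence
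\[
\sum_{C\in\cH}y(C)\ge D\sum_{v\in W}y(v)-\eta D\|y\|_1\qquad\text{and}\qquad\sum_{C\in\cH}|y(C)|\ge\Sigma-2\eta D\|y\|_1\ge\eta D\|y\|_1.
\]
Adding these inequalities gives \eqref{Eq_Dual}.
\end{proof}

\section{Spanning structures}
We now combine the previous sections to tile a ring, and then deduce the results stated in the introduction.

\subsection{Cycle factors in rings}\label{Section_Ring_Proof}
\begin{proof}[Proof of Theorem~\ref{Theorem_Ring}]
Let $\eta\le1/3$ be given by Lemma~\ref{Lemma_Fractional}, and put
\[
\gamma=\frac\eta{r+2},\qquad\sigma=\frac1{5r},\qquad\sigma'=\frac\sigma{50r^2},\qquad\rho=d^{-\sigma'/2r}.
\]
Let $X$ be given by Lemma~\ref{Lemma_Reservoir}. Every vertex lies in at least $(1-r\gamma)D$ cycles whose other vertices avoid $X$. Below, ``typical'' always refers to the ring $G$.

\smallskip
\textbf{Set aside an absorbing set:}
Apply Lemma~\ref{Lemma_Absorbing_Set} to $G-X$ with $m=\lceil\rho n\rceil$, to get a set $Z\subseteq V\setminus X$ and a random set $R\subseteq Z$. For $v\in V$, let $\mathcal R_v$ be the family of typical cycles through $v$ whose other vertices lie in $R$.

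Only $o(d^r)$ cycles are not typical or meet $V\setminus(X\cup Z)$. So all but $o(n)$ vertices $v$ lie in at least $D/2$ typical cycles whose other vertices are in $Z$. For such a vertex, $\mu=\E|\mathcal R_v|\ge\rho^{r-1}D/2$. If two cycles meet only in $v$, then the events that they belong to $\mathcal R_v$ have non-positive covariance. By Lemma~\ref{Lemma_Spread}, the variance of $|\mathcal R_v|$ is therefore at most $\mu r\tau D=o(\mu^2)$. By Chebyshev's inequality, $|\mathcal R_v|\ge\rho^rD$ with probability $1-o(1)$.

Thus we can fix $R$ so that $|\mathcal R_v|\ge\rho^rD$ for all but $o(n)$ vertices $v$, and so that there is a set $A\subseteq V\setminus X$ as in Lemma~\ref{Lemma_Absorbing_Set}.

\smallskip
\textbf{Cover the exceptional vertices:}
Let $B_0$ consist of $A\cup R$, the vertices with $|\mathcal R_v|<\rho^rD$, and the vertices which lie in more than $\gamma D$ cycles that are not typical. Then $|B_0|=o(n)$. Starting from $B=B_0$, repeatedly add to $B$ a new vertex $v$ with $\co(\{v\},B)>\gamma D$, for as long as there is one. Fewer than $|B_0|$ vertices are added. Indeed, otherwise the set $S$ of the first $|B_0|$ added vertices would have $\co(S,B_0\cup S)>\gamma D|S|$, contradicting Lemma~\ref{Lemma_Counting}(b). So $|B|=o(n)$.

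Apply Lemma~\ref{Lemma_Cover} to $B\setminus(A\cup R)$. The resulting tileable set $B^+$ is disjoint from $A\cup R$. Let $W=V\setminus(A\cup R\cup B^+)$. This set is balanced, is disjoint from $B$, and contains $V\setminus(B\cup X)$. Let $\cH$ be the family of typical cycles inside $W$. By the choice of $B$, every vertex of $W$ lies in at least $(1-r\gamma-2\gamma)D=(1-\eta)D$ cycles of $\cH$.

\smallskip
\textbf{Cover almost all of $W$:}
Take the weights $x_C$ from Lemma~\ref{Lemma_Fractional}. Form a hypergraph $H$ on $W$ by keeping each $C\in\cH$ independently with probability $x_CD/2$. By Lemma~\ref{Lemma_Chernoff}, we may assume that all its degrees are $D/2\pm D^{2/3}$. Put $\Delta=D/2+D^{2/3}$, so that the degrees lie between $(1-\Delta^{-1/4})\Delta$ and $\Delta$. By \eqref{Eq_Parameters}, we have $\Delta\ge d$ and $\Delta^\sigma\le d^{1/5}$. In particular the codegrees of $H$ are at most $\tau D\le\Delta^{1-\sigma}$.

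For $v\in W$ and $z\in R$, let $q(v,z)$ be the proportion of the cycles in $\mathcal R_v$ which contain $z$. Let $q_z=\sum_{v\in W}q(v,z)$. By Lemma~\ref{Lemma_Spread}, we have $q(v,z)\le\tau\rho^{-r}$. A cycle belongs to $\mathcal R_v$ for at most one $v\in W$, so $q_z\le2\rho^{-r}$.

For each $z$ with $q_z>1/4r$, define a weight function on $H$ by $\omega_z(C)=\sum_{v\in C}q(v,z)$. Then
\[
\omega_z(E(H))\ge(1-\Delta^{-1/4})\Delta q_z\ge\Delta/8r\ge\Delta^{1+\sigma}\cdot r\tau\rho^{-r}\ge\Delta^{1+\sigma}\max_C\omega_z(C).
\]
The numbers of edges and of weight functions are polynomial in $\Delta$, so Theorem~\ref{Theorem_Nibble} applies. It gives a matching $\mathcal M$ in $H$ with $\omega_z(\mathcal M)\ge(1-2\Delta^{-\sigma'})q_z$ for all these $z$. Let $W'$ be the set of vertices of $W$ which $\mathcal M$ does not cover. For these $z$ we get
\[
\sum_{v\in W'}q(v,z)=q_z-\omega_z(\mathcal M)\le4d^{-\sigma'}\rho^{-r}=o(1).
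\]
Hence $\sum_{v\in W'}q(v,z)\le1/4r$ for every $z\in R$.

\smallskip
\textbf{Finish using the absorbing set:}
Apply Corollary~\ref{Corollary_Haxell} to the random sets $C_v-v$, where $v\in W'$ and $C_v$ is uniform in $\mathcal R_v$. This gives disjoint cycles which cover $W'$ and otherwise use only vertices of $R$. Let $S$ be the set of unused vertices of $R$. We have tiled $V\setminus(A\cup S)$, and $A$ is balanced because it is tileable. So $S$ is balanced, and therefore $A\cup S$ is tileable.
\end{proof}

\subsection{Spanning subdivisions}
A path with prescribed ends can be treated as a cycle, by merging its two ends into one vertex. This reduces Theorem~\ref{Theorem_Subdivision} to Theorem~\ref{Theorem_Ring}.

\begin{proof}[Proof of Theorem~\ref{Theorem_Subdivision}]
Suppose that the theorem fails for some $k$ and $\Delta$, and put $\ell=2k+1$. Then there is a sequence of $(n,d,\lambda)$-graphs $G$ with $\eps_0=\lambda^{2k-1}n/d^{2k}\to0$, each missing some $n$-vertex $(\ell,\Delta)$-subdivision $F$. A graph with an edge has $\lambda\ge1$, so $d\to\infty$.

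We may replace $\lambda$ by $\max(\lambda,\sqrt d)$ and still have $\eps_0\to0$. This is clear when $d>n/2$. When $d\le n/2$, the trace of the square of the adjacency matrix gives $nd\le d^2+n\lambda^2$, and so $\lambda^2\ge d/2$. It follows that $n\le d^{k+1/2}$. By Lemma~\ref{Lemma_Chernoff}, for any $m$, a uniformly random set of $m$ vertices contains $dm/n\pm d^{2/3}$ neighbours of every vertex with probability $1-o(1)$.

\begin{claim}\label{Claim_Linkage}
Fix $r\ge\ell$ and let $m\ge\eps_0^{1/2k}n$. Let $x_1,\dots,x_m$ be distinct vertices, and let $y_1,\dots,y_m$ be distinct vertices. Let $V_2,\dots,V_r$ be disjoint $m$-sets containing none of these vertices. Suppose that every vertex of $G$ has $(1+o(1))dm/n$ neighbours in each of the sets $\{x_1,\dots,x_m\}$, $\{y_1,\dots,y_m\}$, $V_2,\dots,V_r$. Then there are paths of length $r$ from $x_i$ to $y_i$ (cycles when $x_i=y_i$) whose interiors partition $V_2\cup\dots\cup V_r$.
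\end{claim}
\begin{proof}
Let $V_1=[m]$. Join $i\in V_1$ to the neighbours of $x_i$ in $V_2$ and to the neighbours of $y_i$ in $V_r$. Between the other consecutive parts, use the edges of $G$. Put $d'=dm/n$. Each $M_h-\frac{d'}mJ$ is a submatrix of the adjacency matrix of $G$ minus $\frac dnJ$, so it has norm at most $\lambda$. Also $\lambda\ge\sqrt{d'}$, and
\[
(m/d')(\lambda/d')^{2k-1}=\eps_0(n/m)^{2k-1}\le\eps_0^{1/2k}\to0.
\]
In particular $\lambda/d'\to0$, so the same limit holds with $\lfloor(r-1)/2\rfloor\ge k$ in place of $k$. Thus we have a ring with parameters $m,d',\lambda$, and the claim follows from Theorem~\ref{Theorem_Ring}.
\end{proof}

Call the vertices of the multigraph underlying $F$ \emph{branch vertices}. By declaring more vertices to be branch vertices, we may assume that all the paths of $F$ have length between $\ell$ and $2\ell-1$. Every path has at least two interior vertices, so there are at most $n/2$ branch vertices. Orient the paths arbitrarily. Greedily split them into $2\Delta\ell$ classes, so that the paths in each class have a fixed length, distinct first vertices, and distinct last vertices. After passing to a subsequence, each class is either \emph{small}, with $o(n)$ paths, or \emph{large}, with $\Omega(n)$ paths. Choose $m=o(n)$ which is at least $\eps_0^{1/2k}n$, at least $d^{-1/4}n$, and at least the size of every small class.

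Enlarge each small class to exactly $m$ paths by adding dummy paths of the same length on new vertices. Choose a uniformly random injection into $V(G)$ of the branch vertices and the ends of the dummy paths. For each small class, with paths of length $r$, also choose $r-1$ random $m$-sets, so that all the chosen sets are disjoint from each other and from the image of the injection. With probability $1-o(1)$, the following hold.
\begin{itemize}
\item The assumptions of Claim~\ref{Claim_Linkage} are satisfied for every small class.
\item The assumptions on the first and last vertices are satisfied for every large class, with the size of the class in place of $m$.
\item Every vertex has $o(d)$ neighbours in the chosen $m$-sets, and $d|Y|/n+o(d)$ neighbours in the image $Y$ of the branch vertices.
\end{itemize}
Embed the small classes using Claim~\ref{Claim_Linkage}, and discard the dummy paths.

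Let $W$ be the set of vertices which are now unused. Its size is the number of interior vertices of the paths in large classes, and every vertex has $d|W|/n+o(d)$ neighbours in $W$. Partition $W$ at random, giving $r-1$ sets of size $m'$ to each large class with $m'$ paths of length $r$. Since $m'=\Omega(n)$, Lemma~\ref{Lemma_Chernoff} shows that with probability $1-o(1)$ the assumptions of Claim~\ref{Claim_Linkage} hold for every large class. Applying the claim to each of them completes a copy of $F$ in $G$, which is a contradiction.
\end{proof}

\section{Concluding remarks}
\begin{itemize}
\item Corollary~\ref{Corollary_2Factor} gives $C_{2k+2}$-factors under the condition which is optimal for $C_{2k+1}$. The constructions of Alon and Kahale only avoid odd cycles, so they give no reason to think that this is best possible. We do not know the correct eigenvalue condition for factors of even cycles.

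\item The theorem of Morris holds for bijumbled graphs with a minimum degree condition, where one only controls the number of edges between pairs of sets. We use the operator norm throughout, and most importantly in Lemma~\ref{Lemma_Mixing}. It would be interesting to prove Theorem~\ref{Theorem_Factor} for bijumbled graphs.
\end{itemize}

\end{document}
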